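\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[margin=32mm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\DeclarePairedDelimiter\ceil\lceil\rceil
\DeclarePairedDelimiter\floor\lfloor\rfloor
\DeclarePairedDelimiter\ip\langle\rangle
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Rk}{\mathbb{R}_{\geq 0}^k}

\begin{document}
\title{Defective Colouring by Local Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A colouring of a graph has \emph{defect} $d$ if no vertex has more than $d$ neighbours of its own colour. By a theorem of Lov\'asz, about $\Delta/d$ colours suffice for graphs of maximum degree $\Delta$. The standard distributed algorithms that run in $O(\log^*n)$ rounds use about $(\Delta/d)^2$ colours, and it has been open whether this square can be avoided. We prove that it cannot. If $d<\Delta/\sqrt{k}-4\sqrt{\Delta\ln k}$, then $k$-colouring with defect $d$ takes $\Omega(\log_\Delta n)$ rounds deterministically and $\Omega(\log_\Delta\log n)$ rounds with randomness, even on trees. Hence the least number of colours achievable in $O(\log^*n)$ rounds is $(1+o(1))(\Delta/d)^2$ whenever $\sqrt{\Delta\log\Delta}\ll d\ll\Delta$. The previous general lower bound was about $\Delta/d$. For smaller $d$ we find this number to within a factor of $O(\log(d+2))$. We also show that the least defect achievable with three colours is $\frac23\Delta$, up to an additive constant. The proofs turn a weighted neighbour count into an invariant for round elimination.
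\end{abstract}

\maketitle

\section{Introduction}
\label{Intro}

This paper is about the number of colours needed for an improper colouring of a graph when each vertex must choose its colour after seeing only a small part of the graph. A \emph{$k$-colouring} assigns to each vertex a colour in $[k]:=\{1,\dots,k\}$. It has \emph{defect} $d$ if every vertex has at most $d$ neighbours of its own colour. Lov\'asz~\cite{Lovasz} proved that every graph of maximum degree $\Delta$ has a colouring with defect $d$ and $\floor{\frac{\Delta}{d+1}}+1$ colours. Complete graphs show that this is best possible.

We work in Linial's LOCAL model~\cite{Linial}, where in $T$ rounds each vertex of an $n$-vertex graph learns everything within distance $T$ of itself; see Section~\ref{Definitions}. Call a triple $(\Delta,k,d)$ \emph{easy} if some deterministic algorithm finds a $k$-colouring with defect $d$ in $O(\log^*n)$ rounds on all graphs of maximum degree at most $\Delta$. The implied constant may depend on $\Delta$ in any way. Call the triple \emph{hard} if, already on trees of maximum degree at most $\Delta$, such a colouring requires at least
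\[
\tfrac1{24}\log_\Delta n-1\quad\text{and}\quad \tfrac1{48}\log_\Delta\log_2 n-1
\]
rounds for deterministic and randomised algorithms respectively. No hard triple is easy. Let $\kappa(\Delta,d)$ be the least $k$ for which $(\Delta,k,d)$ is easy.

Defective colouring splits a graph into pieces of smaller degree, which makes it a basic tool in distributed algorithms; see \cite{BEK,FK} and the monograph of Barenboim and Elkin~\cite{BE}. They asked for an efficient algorithm that matches the bound of Lov\'asz up to a constant factor \cite[Open Problem~11.7]{BE}. Polylogarithmically many rounds are now known to suffice \cite{CPS,GHK,RG}. The question has remained open for $O(\log^*n)$ rounds, which is the time that the classical algorithms take. More generally, Balliu, Brandt, Kuhn and Olivetti~\cite{BBKO} asked which triples are easy; see also \cite{BHLOS,BBKOS}. We show that $O(\log^*n)$ rounds do not suffice to match the bound of Lov\'asz, and we determine $\kappa(\Delta,d)$ asymptotically over a wide range.

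\subsection{Many Colours}

The upper bound is due to Barenboim, Elkin and Kuhn. It is the square of the bound of Lov\'asz.

\begin{thm}[\cite{BEK}]
\label{Upper}
For every integer $p\geq1$, the triple $(\Delta,p^2,\floor{\Delta/p})$ is easy. Thus $\kappa(\Delta,d)\leq(\floor{\frac{\Delta}{d+1}}+1)^2$.
\end{thm}

Also $\kappa(\Delta,d)\leq\Delta+1$, since $(\Delta,\Delta+1,0)$ is easy~\cite{Linial}. To our knowledge, the strongest lower bound for general $k$ is the following consequence of a theorem on arbdefective colouring.

\begin{thm}[\cite{BBKO}]
\label{OldLower}
If $k(d+1)\leq\Delta$, then $(\Delta,k,d)$ is not easy.
\end{thm}

Theorem~\ref{OldLower} holds on trees, but it demands no more colours than the theorem of Lov\'asz supplies. Our main result closes the quadratic gap.

\begin{thm}[\S\ref{ManyColours}]
\label{Main}
For integers $k\geq2$, $d\geq0$ and $\Delta\geq 1$, the triple $(\Delta,k,d)$ is hard if
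\[
d<\frac{\Delta}{\sqrt k}-4\sqrt{\Delta\ln k}.
\]
\end{thm}

So for fixed $p$, the least defect that is easy with $p^2$ colours is $\Delta/p-O(\sqrt\Delta)$. Taking $k=\floor{(1-\epsilon)(\Delta/d)^2}$ for small fixed $\epsilon>0$, we see that even the leading constant in Theorem~\ref{Upper} is optimal.

\begin{cor}
\label{Asymptotic}
If $d/\sqrt{\Delta\ln\Delta}\to\infty$ and $d/\Delta\to0$, then $\kappa(\Delta,d)=(1+o(1))(\Delta/d)^2$.
\end{cor}

\subsection{Three Colours}

More was known for two and three colours. Balliu, Hirvonen, Lenzen, Olivetti and Suomela~\cite{BHLOS} proved that $(\Delta,2,\Delta-2)$ is not easy, and that three colours allow defect about $\frac23\Delta$ in $O(\log^*n)$ rounds. Balliu, Brandt, Kuhn, Olivetti and Saarhelo proved the next result with computer assistance.

\begin{thm}[\cite{BBKOS}]
\label{OldThree}
If $d\leq\frac12(\Delta-3)$, then $(\Delta,3,d)$ is not easy.
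\end{thm}

For large $\Delta$, Theorem~\ref{Main} already raises the coefficient $\frac12$ to $\frac1{\sqrt3}$. A variant of its proof gives the right coefficient.

\begin{thm}[\S\ref{ThreeColours}]
\label{Three}
If $0\leq d\leq\floor{\frac23\Delta}-3$, then $(\Delta,3,d)$ is hard.
\end{thm}

The triple $(\Delta,3,\floor{\frac23\Delta})$ is easy (see Lemma~\ref{Sweeps}), so the least easy defect for three colours is one of three consecutive integers.

\subsection{Generalisation}

When $d$ is small, it is better to divide the colours into blocks and to treat each block separately. Theorem~\ref{Main} is the case $q=1$ of the following result.

\begin{thm}[\S\ref{ManyColours}]
\label{Blocks}
Let $q,m\geq1$, $\ell\geq2$ and $d\geq0$ be integers with $d<m/\sqrt\ell-4\sqrt{m\ln\ell}$. Then $(\Delta,k,d)$ is hard whenever $\Delta\geq qm$ and $k\leq q\ell$.
\end{thm}

\begin{cor}[\S\ref{ManyColours}]
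\label{AllDefects}
For all integers $\Delta\geq1$ and $d\geq0$,
\[
\min\Big\{\frac{\Delta^2}{4(d+1)^2},\,\frac{\Delta}{260\ln(d+2)}\Big\}
<\kappa(\Delta,d)\leq
\min\Big\{\Big(\frac{\Delta}{d+1}+1\Big)^2,\,\Delta+1\Big\}.
\]
\end{cor}

These bounds agree up to a constant factor for $\sqrt{\Delta\ln\Delta}\leq d\leq\Delta$. For smaller $d$, we do not know whether the logarithm can be removed.

\subsection{The Method}

A weighted count resembling ours appears in the extension lemma of Hendrey and Wood~\cite{HW}. Suppose that the vertices of a graph are partitioned into sets $A$ and $B$, and that $A$ is $k$-coloured with defect $d$. Their lemma extends this colouring to $B$, provided that each $v\in B$ satisfies
\[
(d+1)\deg_A(v)+\deg_B(v)<(d+1)k.
\]
The idea is to count neighbours at two rates. A neighbour that rules out a colour for $v$ puts a large charge on that colour, and a neighbour that merely shares a colour with $v$ puts a charge of $1$ on it. The vertex needs a colour whose total charge is small. Hendrey and Wood then play this condition at the vertices against a bound on what each edge contributes at its two ends.

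We use a similar count to prove impossibility. An algorithm determines, at each end of each edge, a convex set of charge vectors that the other end can impose. Correctness of the algorithm means that some colour always stays lightly charged. The new ingredient is the relation across an edge: the set at one end contains the anti-blocker of the set at the other end. This relation survives the elimination of any number of rounds. When no rounds remain, the two ends of a typical edge look alike. Since the Euclidean ball is self-dual, each neighbour can then put a charge of nearly $1/\sqrt k$ on every colour at once. This is the source of the square.

The framework around this argument is known. Round elimination comes from \cite{Linial,BFHKLRSU,Brandt}, and invariants that survive every round are used in \cite{BBKO,BBKOS}. Regarding the two sides of an edge as opposing players is the method of Marks~\cite{Marks}. Identifier graphs come from \cite{BGR,BCGGRV}, anti-blockers from Fulkerson~\cite{Fulkerson}, and our potential function is of the kind used by Erd\H{o}s and Selfridge~\cite{ES}.

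\section{Definitions}
\label{Definitions}

An input to an algorithm is a graph with vertex set $[n]$, the names of the vertices serving as identifiers. Allowing larger identifiers only makes a problem harder. Every vertex knows $n$ and $\Delta$. In a \emph{deterministic $T$-round algorithm}, the colour of a vertex $v$ is a function of $v$ and of the labelled subgraph induced by the vertices within distance $T$ of $v$. (Other common conventions change $T$ by at most $1$.) In a \emph{randomised} algorithm, each vertex also carries an independent random string, and the whole colouring must be correct with probability at least $1-\frac1n$.

Let $e_1,\dots,e_k$ be the standard basis of $\mathbb{R}^k$, and let $\|\cdot\|$ be the Euclidean norm. A \emph{corner} is a non-empty, possibly unbounded, polyhedron $K\subseteq\Rk$ such that $u\in K$ and $0\leq u'\leq u$ imply $u'\in K$. The \emph{join} $\bigvee_jK_j$ of finitely many corners is the closed convex hull of their union, and the empty join is $\{0\}$. For bounded corners, taking the closure is unnecessary. Finite joins and intersections of corners are corners. So are the \emph{anti-blocker} of $K$ and the \emph{restriction} of $K$ to a set $P\subseteq[k]$, defined by
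\[
K^*:=\{y\in\Rk:\ip{u,y}\leq1\text{ for all }u\in K\},\qquad
K|_P:=\{u\in K:u_c=0\text{ for all }c\notin P\}.
\]
We use three standard facts.
\begin{enumerate}[(C1)]
\item If $z\in\Rk\setminus K$, then $\ip{z,y}>1$ for some $y\in K^*$. Hence $K^{**}=K$, and $(\bigcap_jK_j)^*=\bigvee_jK_j^*$.
\item Each point of $\bigvee_jK_j$ lies in the join of at most $k+1$ of the $K_j$.
\item Restriction to $P$ commutes with intersections and with joins.
\end{enumerate}
For (C1), separate $z$ from $K$ by a linear functional, replace its negative coefficients by $0$, and rescale. Thus $K\mapsto K^*$ is an inclusion-reversing involution on corners, so it exchanges intersections and joins. Fact (C2) is Carath\'eodory's theorem applied to the vertices and extreme rays of the $K_j$; see \cite[Theorem~17.1]{Rockafellar}. Fact (C3) holds because $K|_P$ is both a section and a coordinate projection of $K$.

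\section{Using Identifier Graphs}
\label{Identifiers}

In this section we replace an algorithm by a rule for colouring subtrees of one fixed graph. Fix integers $\Delta\geq3$ and $T\geq0$, and let
\[
D:=\Delta^{12}\quad\text{and}\quad N:=D^{2T+2}.
\]

\begin{lem}
\label{Host}
There is a graph $H$ with vertex set $[N]$ and with no cycle of length at most $2T+2$, such that every vertex has degree $0$ or at least $\Delta$, and for every $S\subseteq[N]$,
\begin{equation}
\label{Density}
\Big|\,|E(H[S])|-\frac{D|S|^2}{2N}\Big|\leq5\Delta^6N.
\end{equation}
\end{lem}

\begin{proof}
Join each pair of vertices independently with probability $D/N$. The number of edges in $S$ is binomial with mean $\mu\leq DN/2$, and $\mu$ differs from $D|S|^2/(2N)$ by at most $D/2$. By Chernoff's inequality, this number deviates from $\mu$ by more than $x:=2\sqrt DN$ with probability at most $2\exp(-x^2/(2\mu+x))\leq2e^{-2N}$. So with probability greater than $\frac12$, no set $S$ has such a deviation. The expected number of cycles of length at most $2T+2$ is at most $\sum_{j=3}^{2T+2}D^j/(2j)\leq N/3$. So with probability at least $\frac23$, there are at most $N$ of them.

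Take a graph with both properties, and delete one edge from each short cycle. Then, while some vertex has degree between $1$ and $\Delta-1$, delete the edges at that vertex. At most $N+\Delta N$ edges are deleted in total. Since $2\sqrt DN+D/2+N+\Delta N\leq5\Delta^6N$, the resulting graph is as required.
\end{proof}

Fix such a graph $H$. Given $f:[N]\to[0,1]$, apply \eqref{Density} to a random set $S$ that contains each vertex $a$ independently with probability $f(a)$. Since $\mathbb{E}(|S|^2)\geq(\mathbb{E}|S|)^2$, we obtain
\begin{equation}
\label{Fractional}
\sum_{ab\in E(H)}f(a)f(b)\geq\frac{D}{2N}\Big(\sum_af(a)\Big)^2-5\Delta^6N.
\end{equation}

An \emph{$r$-ball} is a subtree of $H$ of depth $r$, rooted at a non-isolated vertex of $H$, in which every vertex at depth less than $r$ has degree $\Delta$. A \emph{rule} is a function that assigns a colour in $[k]$ to each $T$-ball. A $(T+1)$-ball contains exactly one $T$-ball around its root and exactly one around each neighbour of its root, so a rule gives a colour to each of these $\Delta+1$ vertices. The rule has \emph{defect} $d$ if, in every $(T+1)$-ball, at most $d$ neighbours of the root get the same colour as the root.

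The randomised case of the next lemma follows an argument of Chang, Kopelowitz and Pettie~\cite{CKP}.

\begin{lem}
\label{Reduction}
Suppose that for every $T\geq0$ there is no rule with $k$ colours and defect $d$. Then $(\Delta,k,d)$ is hard.
\end{lem}

\begin{proof}
Consider a $T$-round algorithm for $n$-vertex trees, where $n\geq N$. Every $(T+1)$-ball extends to a tree with vertex set $[n]$ and maximum degree $\Delta$: attach the unused vertices, as a path, to a leaf at depth $T+1$. Neither the root nor any of its neighbours sees this path. Thus a deterministic algorithm defines a rule with defect $d$. Hence a deterministic algorithm can exist only if $n<N=\Delta^{24(T+1)}$.

Now suppose that the algorithm is randomised and $n\geq2^{N^2}$. Give each vertex of $H$ an independent random string. The algorithm then defines a random rule, which fails on any given $(T+1)$-ball with probability at most $\frac1n$. There are fewer than $2^{N^2}$ such balls, so some choice of strings gives a rule with defect $d$. Hence a randomised algorithm can exist only if $\log_2n<N^2=\Delta^{48(T+1)}$.
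\end{proof}

\section{Charges and Round Elimination}
\label{Charges}

This section contains the argument that is common to all our lower bounds. Fix a rule with $k$ colours and defect $d$. Also fix $M\in(1,\infty]$, which is the charge for ruling out a colour. We read $1/\infty$ as $0$.

Let $ab$ be an edge of $H$, and let $0\leq r\leq T$. An \emph{$r$-view} on $(a,b)$ is a pair $(A,B)$, where $A$ is a subtree of $H-b$ rooted at $a$, and $B$ is a subtree of $H-a$ rooted at $b$, such that both trees have depth $r$, and every vertex at depth less than $r$ has $\Delta-1$ children. For $r<T$, we write $A'$ and $B'$ for extensions of $A$ and $B$ by one further level of this kind. By the degree and girth conditions in Lemma~\ref{Host}, extensions exist, and the two trees remain disjoint however the extensions are chosen.

We now define a corner $W(A,B)$ for each view. Informally, it consists of the charge vectors that the side of $b$ can impose on the colours of $a$. A $T$-view, together with the edge $ab$, contains $T$-balls around $a$ and $b$. So it determines a colour $\alpha$ for $a$ and a colour $\beta$ for $b$. For such a view, let $W(A,B)$ be the set of $u\in\Rk$ with
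\[
u_c\leq M\ \text{ for all }c\neq\alpha,\qquad\text{and}\qquad
u_\alpha\leq\begin{cases}1&\text{if }\alpha=\beta,\\ 1/M&\text{if }\alpha\neq\beta.\end{cases}
\]
For an $r$-view with $r<T$, define recursively
\begin{equation}
\label{Recursion}
W(A,B):=\bigcap_{A'}\,\bigvee_{B'}W(A',B').
\end{equation}
There is only one $0$-view on $(a,b)$, and we denote its corner by $W(a,b)$. If $M<\infty$, then by induction every view satisfies
\begin{equation}
\label{Cubes}
[0,1/M]^k\subseteq W(A,B)\subseteq[0,M]^k.
\end{equation}

The small charge $1/M$ is there to make the following lemma true.

\begin{lem}
\label{Edge}
$W(A,B)^*\subseteq W(B,A)$ for every view $(A,B)$.
\end{lem}

\begin{proof}
We use downward induction on the depth $r$. Let $r=T$, let $\alpha$ and $\beta$ be as above, and let $y\in W(A,B)^*$. Testing $y$ against multiples of $e_c$ shows that $y_c\leq1/M$ for all $c\neq\alpha$. In the same way, $y_\alpha\leq1$ if $\alpha=\beta$, and $y_\alpha\leq M$ if $\alpha\neq\beta$. In both cases $y\in W(B,A)$.

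Now let $r<T$, and fix an extension $B'$ of $B$. By \eqref{Recursion}, we have $W(A,B)\supseteq\bigcap_{A'}W(A',B')$. By (C1) and induction,
\[
W(A,B)^*\subseteq\Big(\bigcap_{A'}W(A',B')\Big)^*=\bigvee_{A'}W(A',B')^*\subseteq\bigvee_{A'}W(B',A').
\]
The intersection of the right-hand side over all $B'$ is $W(B,A)$.
\end{proof}

We turn to the condition at a vertex. An \emph{obstruction} is a set $\OO$ of $\Delta$-tuples of vectors in $\Rk$, such that every $(u^1,\dots,u^\Delta)\in\OO$ has the following two properties.
\begin{enumerate}[(O1)]
\item There is no colour $\alpha$ and set $F\subseteq[\Delta]$ with $|F|\leq d$, such that $u^i_\alpha\leq1$ for all $i\in F$, and $u^i_\alpha\leq1/M$ for all $i\notin F$.
\item If $u^i$ lies in the join of a non-empty family of corners of the form $W(A,B)$, then $u^i$ can be replaced by a vector from one member of the family so that the tuple stays in $\OO$.
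\end{enumerate}
Roughly, (O1) says that every colour is overcharged, and (O2) says that this can be maintained as more of the tree is revealed.

\begin{lem}
\label{Vertex}
Let $\OO$ be an obstruction, and let $0\leq r\leq T$. Let $X$ be an $(r+1)$-ball whose root $a$ has neighbours $b_1,\dots,b_\Delta$, in any order. Let $(A_i,B_i)$ be the $r$-view on $(a,b_i)$ contained in $X$. Then no tuple in $\OO$ belongs to $W(A_1,B_1)\times\dots\times W(A_\Delta,B_\Delta)$.
\end{lem}

\begin{proof}
We use downward induction on $r$. Suppose that $(u^1,\dots,u^\Delta)$ is such a tuple. If $r=T$, let $\alpha$ be the colour of $a$, and let $F$ be the set of $i$ such that $b_i$ has colour $\alpha$. Then $|F|\leq d$, contrary to (O1).

Now let $r<T$. For each $i$, the ball $X$ contains an extension $A_i'$ of $A_i$, namely the component of $X-ab_i$ that contains $a$. By \eqref{Recursion}, $u^i$ lies in the join of the corners $W(A_i',B_i')$, taken over all extensions $B_i'$ of $B_i$. Apply (O2) for $i=1,\dots,\Delta$ in turn. We obtain extensions $B_1',\dots,B_\Delta'$ and a tuple in $\OO$ that belongs to $W(A_1',B_1')\times\dots\times W(A_\Delta',B_\Delta')$. By the girth condition, $X\cup B_1'\cup\dots\cup B_\Delta'$ is an $(r+2)$-ball. Its $(r+1)$-view on $(a,b_i)$ is $(A_i',B_i')$. This contradicts the induction hypothesis.
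\end{proof}

The last step is to pass from corners that depend on an edge to corners that depend on a single vertex.

\begin{lem}
\label{Last}
Suppose that an obstruction contains a tuple $(z^1,\dots,z^\Delta)$ of non-zero vectors. Then there are a vector $z\in\{z^1,\dots,z^\Delta\}$, a set $S\subseteq[N]$ with $|S|\geq N/\Delta$, and a graph $H'$ obtained from $H[S]$ by deleting at most $\Delta(k+1)N$ edges, such that the corners
\[
K_a:=\bigvee_{b\,:\,ab\in E(H')}W(a,b)\qquad(a\in S)
\]
satisfy the following:
\begin{enumerate}[(a)]
\item $z\notin K_a$ for every $a\in S$;
\item $\ip{y,y'}\leq1$ whenever $ab\in E(H')$, $y\in K_a^*$ and $y'\in K_b^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a vertex $a$ of $H$. For $i=1,2,\dots$ in turn, try to choose a set $Y_i$ of at most $k+1$ neighbours of $a$, disjoint from $Y_1,\dots,Y_{i-1}$, such that $z^i\in\bigvee_{b\in Y_i}W(a,b)$. Each $Y_i$ is non-empty, since $z^i\neq0$. Suppose that all $\Delta$ sets can be chosen. Applying (O2) for each $i$ gives distinct neighbours $b_i\in Y_i$ and a tuple of the obstruction in $W(a,b_1)\times\dots\times W(a,b_\Delta)$. This contradicts Lemma~\ref{Vertex} with $r=0$.

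So the process first fails at some index $i(a)$. Call the vertices in $Y_1\cup\dots\cup Y_{i(a)-1}$ \emph{exceptional} for $a$. By (C2), $z^{i(a)}$ is not in the join of the corners $W(a,b)$ over the non-exceptional neighbours $b$ of $a$.

Some index $i$ satisfies $i(a)=i$ for all $a$ in a set $S$ of at least $N/\Delta$ vertices. Let $z:=z^i$. Obtain $H'$ from $H[S]$ by deleting each edge in which one end is exceptional for the other. Then at most $\Delta(k+1)N$ edges are deleted, and (a) holds. For $ab\in E(H')$, Lemma~\ref{Edge} gives $K_a^*\subseteq W(a,b)^*\subseteq W(b,a)\subseteq K_b$, which implies (b).
\end{proof}

\section{Defective Colouring with Many Colours}
\label{ManyColours}

Here we take $M$ finite and prove Theorem~\ref{Blocks}, and with it Theorem~\ref{Main}.

\begin{proof}[Proof of Theorem~\ref{Blocks}]
Hardness is preserved by increasing $\Delta$ or decreasing $k$, so we may assume that $\Delta=qm$ and $k=q\ell$. Define $\delta$ by $d=(1-4\delta)m/\sqrt\ell$, and let $M:=\sqrt\ell/\delta$. The assumption on $d$ says that
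\begin{equation}
\label{Delta}
\sqrt{\frac{\ell\ln\ell}{m}}<\delta\leq\frac14.
\end{equation}
Thus $m>16\ell\ln\ell$ and $M^2<m/\ln\ell$. In particular,
\begin{equation}
\label{Crude}
\Delta>22,\qquad k\leq\Delta,\qquad M^2\leq2\Delta,\qquad\delta\geq1/\Delta.
\end{equation}
By Lemma~\ref{Reduction}, it suffices to derive a contradiction from a rule with $k$ colours and defect $d$. Define the corners $W(A,B)$ from this rule and from $M$.

Partition $[k]$ into sets $J_1,\dots,J_q$ of size $\ell$, and partition $[\Delta]$ into sets $I_1,\dots,I_q$ of size $m$. Let
\[
\theta:=\Big(1-\frac1M\Big)^d\Big(1-\frac1{M^2}\Big)^m
\qquad\text{and}\qquad
\Phi_j(u^1,\dots,u^\Delta):=\sum_{c\in J_j}\prod_{i\in I_j}\Big(1-\frac{u^i_c}{M}\Big).
\]
Let $\OO$ be the set of $\Delta$-tuples of vectors in $[0,M]^k$ for which $\Phi_j<\theta$ for every $j\in[q]$.

\begin{claim}
$\OO$ is an obstruction.
\end{claim}

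\begin{proof}
Suppose that $\alpha$ and $F$ are as in (O1), with $\alpha\in J_j$. Every term of $\Phi_j$ is non-negative, and the term with $c=\alpha$ is at least $\theta$. So the tuple is not in $\OO$, which proves (O1).

For (O2), let $i\in I_j$. By \eqref{Cubes}, the corners in the given family lie in $[0,M]^k$. So $u^i$ is a convex combination of vectors from these corners. Since $\Phi_j$ is an affine function of $u^i$, one of these vectors can replace $u^i$ without increasing $\Phi_j$. No other $\Phi_{j'}$ depends on $u^i$.
\end{proof}

For $j\in[q]$ and $i\in I_j$, let $z^i:=\frac{1-\delta}{\sqrt\ell}\sum_{c\in J_j}e_c$. Then $\|z^i\|=1-\delta$.

\begin{claim}
$(z^1,\dots,z^\Delta)\in\OO$.
\end{claim}

\begin{proof}
Let $\mu:=\delta m/\ell$. Then $d/M=(1-4\delta)\mu$ and $m/M^2=\delta\mu$. We have $1/M\leq\delta$, and $-\ln(1-x)\leq x/(1-\delta)$ for $0\leq x\leq\delta$. Hence
\[
-\ln\theta\leq\frac{d/M+m/M^2}{1-\delta}=\frac{1-3\delta}{1-\delta}\,\mu\leq(1-2\delta)\mu.
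\]
By \eqref{Delta}, we have $\ln\ell<\delta\mu$. So for each $j$,
\[
\Phi_j(z^1,\dots,z^\Delta)=\ell\Big(1-\frac{(1-\delta)\delta}{\ell}\Big)^m\leq\ell\,e^{-(1-\delta)\mu}<e^{-(1-2\delta)\mu}\leq\theta.\qedhere
\]
\end{proof}

Let $z$, $S$, $H'$ and $K_a$ be given by Lemma~\ref{Last}. For each $a\in S$, there is a vector
\[
y^a\in K_a^*\cap[0,M]^k\quad\text{with}\quad\ip{z,y^a}>1.
\]
Indeed, if $a$ has a neighbour in $H'$, then $K_a^*\subseteq[0,M]^k$ by \eqref{Cubes}, and (C1) supplies $y^a$. Otherwise $K_a=\{0\}$, and we take $y^a:=(M,\dots,M)$.

Let $\bar y$ be the average of $y^a$ over $a\in S$. Then $\ip{z,\bar y}>1$, so by the Cauchy--Schwarz inequality,
\[
\|\bar y\|^2>(1-\delta)^{-2}\geq1+2\delta.
\]
Let $\rho:=D|S|^2/(2N)$, and let $\Sigma$ be the sum of $\ip{y^a,y^b}$ over all edges $ab$ of $H[S]$. For each colour $c$, apply \eqref{Fractional} with $f(a):=y^a_c/M$ for $a\in S$ and $f(a):=0$ otherwise. Summing over $c$ gives
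\[
\Sigma\geq\rho\|\bar y\|^2-5kM^2\Delta^6N\geq(1+2\delta)\rho-5kM^2\Delta^6N.
\]
On the other hand, each edge of $H'$ contributes at most $1$ to $\Sigma$ by Lemma~\ref{Last}(b), and each other edge of $H[S]$ contributes at most $kM^2$. By \eqref{Density},
\[
\Sigma\leq\rho+5\Delta^6N+kM^2\Delta(k+1)N.
\]
Since $|S|\geq N/\Delta$, we have $2\rho\geq\Delta^{10}N$. Combining the two bounds on $\Sigma$ and using \eqref{Crude},
\[
\Delta^9N\leq2\delta\rho\leq(10\Delta^8+5\Delta^6+4\Delta^4)N\leq19\Delta^8N.
\]
This is impossible, since $\Delta>22$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{AllDefects}]
The upper bound was noted in Section~\ref{Intro}. Let $k$ be a positive integer that is at most the stated lower bound. We show that $(\Delta,k,d)$ is not easy. We have $d<\Delta$, so for $k=1$ the required colouring need not exist. Assume that $k\geq2$, and let $\ell:=(d+2)^2$.

If $k<\ell$, then $\Delta\geq260k\ln(d+2)\geq64k\ln k$. Hence
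\[
\frac\Delta{\sqrt k}-4\sqrt{\Delta\ln k}\geq\frac{\Delta}{2\sqrt k}\geq d+1,
\]
and Theorem~\ref{Main} applies.

If $k\geq\ell$, let $q:=\ceil{k/\ell}$ and $m:=\ceil{64\ell\ln\ell}$. Then $m/\sqrt\ell-4\sqrt{m\ln\ell}\geq m/(2\sqrt\ell)>d$. Also $qm\leq(2k/\ell)\cdot65\ell\ln\ell=260k\ln(d+2)\leq\Delta$. So Theorem~\ref{Blocks} applies.
\end{proof}

\section{Defective Colouring with Three Colours}
\label{ThreeColours}

For three colours we take $M=\infty$ and let each neighbour charge only two colours. The gain comes from the fact that only ten corners can then arise on a given pair of colours.

\begin{proof}[Proof of Theorem~\ref{Three}]
The assumption implies that $\Delta\geq5$. By Lemma~\ref{Reduction}, it suffices to derive a contradiction from a rule with three colours and defect $d$. Define the corners $W(A,B)$ with $M=\infty$.

Let $P=\{c,c'\}$ be a pair of colours. Among the non-negative vectors supported on $P$, consider the nine rectangles $R(x,x'):=\{u:u_c\leq x,\ u_{c'}\leq x'\}$ with $x,x'\in\{0,1,\infty\}$, and the triangle $\{u:u_c+u_{c'}\leq1\}$. Call these ten corners \emph{simple}.

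An intersection of simple corners is clearly simple. For a family of simple corners, let $x$ and $x'$ be the suprema of $u_c$ and $u_{c'}$ over their union. If $x=x'=1$ and no member is $R(1,1)$, then the join is the triangle. In every other case the join is $R(x,x')$. Now $W(A,B)|_P$ is a rectangle for every $T$-view. By (C3) and \eqref{Recursion}, $W(A,B)|_P$ is simple for every view.

Consider $\Delta$-tuples $(u^1,\dots,u^\Delta)$ in which each entry has the form $e_c$, or $2e_c$, or $e_c+e_{c'}$ with $c\neq c'$. A colour $c$ is \emph{dead} if some entry equals $2e_c$, and is \emph{live} otherwise. The \emph{load} of $c$ is $\sum_iu^i_c$. Let $\OO$ be the set of such tuples in which every live colour has load at least $d+\lambda$, where $\lambda$ is the number of live colours.

\begin{claim}
$\OO$ is an obstruction.
\end{claim}

\begin{proof}
A colour $\alpha$ as in (O1) would be live and would have load at most $d$. This is impossible for a tuple in $\OO$.

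For (O2), suppose that $u^i$ lies in the join of a family of corners $W(A,B)$, but in no member of the family. By (C3) and the above description of joins, $u^i=e_c+e_{c'}$ for some pair $\{c,c'\}$. Moreover, after possibly swapping $c$ and $c'$, some member contains $2e_c$ and some member contains $e_{c'}$. If $c$ is live, replace $u^i$ by $2e_c$. Then $\lambda$ decreases by $1$, and each load decreases by at most $1$. If $c$ is dead, replace $u^i$ by $e_{c'}$. Then the live colours and their loads are unchanged. In both cases the tuple stays in $\OO$.
\end{proof}

Choose vectors $z^1,\dots,z^\Delta$ of the form $e_c+e_{c'}$, using each of the three pairs at most $\ceil{\Delta/3}$ times. Every colour has load at least $\floor{2\Delta/3}\geq d+3$, so this tuple is in $\OO$. Let $z=e_c+e_{c'}$, $S$, $H'$ and $K_a$ be given by Lemma~\ref{Last}.

For $a\in S$, the restriction of $K_a$ to $\{c,c'\}$ is simple and does not contain $z$. So it lies in the triangle, or in $R(0,\infty)$, or in $R(\infty,0)$. Accordingly, $K_a^*$ contains $e_c+e_{c'}$, or $2e_c$, or $2e_{c'}$. One of these three vectors, say $y$, lies in $K_a^*$ for all $a$ in a set $S'\subseteq S$ with $|S'|\geq N/(3\Delta)$. By \eqref{Density}, the number of edges of $H'[S']$ is at least
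\[
\Big(\frac{\Delta^{10}}{18}-5\Delta^6-4\Delta\Big)N>0.
\]
Applying Lemma~\ref{Last}(b) to one of these edges gives $\ip{y,y}\leq1$. But $\ip{y,y}\geq2$.
\end{proof}

\section{Majority Colouring}
\label{Majority}

A colouring is a \emph{$\frac1p$-majority colouring} if every vertex $v$ has at most $\deg(v)/p$ neighbours of its own colour. Any $p$-colouring with the fewest monochromatic edges has this property~\cite{Lovasz}. We finish by finding exactly how many colours a fast algorithm needs.

The upper bound is the two-sweep algorithm of \cite{BEK}, in the list form used by Fuchs and Kuhn~\cite{FK}. We include the short proof. The choice $(k,s)=(p^2,p)$ gives Theorem~\ref{Upper}, and the choice $(k,s)=(3,2)$ shows that $(\Delta,3,\floor{\frac23\Delta})$ is easy.

\begin{lem}[\cite{BEK,FK}]
\label{Sweeps}
Let $1\leq s\leq k$ be integers. In $O(\Delta^2+\log^*n)$ rounds, a deterministic algorithm finds a $k$-colouring in which each vertex $v$ has at most $\max\{\frac sk,\frac1s\}\deg(v)$ neighbours of its own colour.
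\end{lem}

\begin{proof}
Find a proper colouring with $O(\Delta^2)$ classes in $O(\log^*n)$ rounds~\cite{Linial}, and order the classes. Say that $v$ has $\deg^-(v)$ neighbours in earlier classes and $\deg^+(v)$ in later classes.

First go through the classes in order. Each vertex $v$ lists the $s$ colours that occur least often in the lists of its earlier neighbours. These colours occur there at most $\frac{s^2}{k}\deg^-(v)$ times in total. Then go through the classes in reverse order. Each vertex $v$ takes the colour in its list that minimises the number of earlier neighbours listing it plus the number of later neighbours that have taken it. This minimum is at most $\frac sk\deg^-(v)+\frac1s\deg^+(v)$, and it bounds the number of neighbours that end with the colour of $v$.
\end{proof}

\begin{thm}
\label{MajorityTheorem}
Let $p\geq2$ and $\Delta>128p^6\ln p$ be fixed integers. The least number of colours with which graphs of maximum degree at most $\Delta$ can be $\frac1p$-majority coloured in $O(\log^*n)$ rounds is exactly $p^2$.
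\end{thm}

\begin{proof}
By Lemma~\ref{Sweeps}, $p^2$ colours suffice. A $\frac1p$-majority colouring has defect $\floor{\Delta/p}$. For $k=p^2-1$,
\[
\frac\Delta{\sqrt k}-\frac\Delta p\geq\frac{\Delta}{2p^3}>4\sqrt{2\Delta\ln p}>4\sqrt{\Delta\ln k}.
\]
So $(\Delta,p^2-1,\floor{\Delta/p})$ is hard by Theorem~\ref{Main}.
\end{proof}

In particular, every graph has a $2$-colouring in which each vertex agrees with at most half of its neighbours, but for large $\Delta$ a fast algorithm needs four colours to achieve this.

For a fixed number of colours $k$, the least easy defect is now known asymptotically when $k\leq3$ or $k$ is a square. The first remaining case is $k=5$, where it lies between $(1/\sqrt5-o(1))\Delta$ and $\Delta/2$.

\end{document}
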